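\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{para}[equation]{}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Kill}{Kill}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Zm}[1]{\Z/{#1}\Z}
\newcommand{\kx}{k^\times}
\newcommand{\qform}[1]{{\left\langle{#1}\right\rangle}}

\title{The degree 5 invariant of $E_8$ and Pfister forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

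Fields have characteristic 0 unless we say otherwise. Let $E_8$ be the split group of that type, and identify $H^1(k,E_8)$ with the set of isomorphism classes of $k$-groups of type $E_8$. Such a group $G$ has a Rost invariant $r(G)\in H^3(k,\Q/\Z(2))$, see \cite{GMS}. As in \cite{GS}, let
\[
H^1(k,E_8)_0:=\{G\in H^1(k,E_8)\mid \text{the order of $r(G)$ is odd}\}.
\]
Semenov \cite[Th.~8.7]{Sem} constructed an invariant $u\colon H^1(*,E_8)_0\to H^5(*,\Zm2)$ with the following property:
\begin{equation}\label{odd.split}
\parbox{4in}{\emph{$u(G)$ vanishes exactly when $G$ has a splitting field of odd degree.}}
\end{equation}

The construction is motivic and does not provide a formula. Garibaldi and Semenov \cite{GS} evaluated $u$ on the groups coming from $\Spin_{16}$, and on the group $t(A)$ that Tits's construction attaches to an Albert algebra $A$ and the octonion algebra with invariant $f_3(A)$. Their main formula is
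\begin{equation}\label{GS.formula}
u(t(A))=f_5(A).
\end{equation}
For general $G$, it seems to have remained unknown whether $u(G)$ is a symbol, and to what extent it determines $G$. The first question is a case of the conjecture that a class having a norm variety is a symbol \cite[\S4]{Sem}. See \cite{GHZ} for a recent account of the related conjecture on binary motives, and for a case of type $^2E_6$.

In this note we answer both questions by classifying all of $H^1(k,E_8)_0$ up to extensions of odd degree. We write $e_n\colon I^nk\to H^n(k,\Zm2)$ for the usual invariants of quadratic forms.

\begin{thm}\label{main}
Let $k$ be a field of any characteristic. To each $5$-Pfister quadratic form $\pi$ over $k$ one can attach, compatibly with field extensions, a group $E(\pi)$ of type $E_8$ with Rost invariant zero, so that the following hold.
\begin{enumerate}
\item For every $G\in H^1(k,E_8)_0$ there is a unique $5$-Pfister form $\pi_G$ over $k$ such that $G$ and $E(\pi_G)$ become isomorphic over an extension of odd degree.
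\item In characteristic $0$, we have $u(G)=e_5(\pi_G)$. Moreover $E(\pi)\cong t(A)$ for every reduced Albert algebra $A$ with $f_5(A)=e_5(\pi)$.
\end{enumerate}
\end{thm}

Thus $u(G)$ is a symbol over $k$ itself, every $G\in H^1(k,E_8)_0$ comes from Tits's construction after an extension of odd degree, and \eqref{odd.split} improves to:
\begin{equation}\label{odd.iso}
\parbox{4in}{\emph{$u(G)=u(G')$ exactly when $G$ and $G'$ become isomorphic over an extension of odd degree.}}
\end{equation}
Part (1) also extends the invariant to all characteristics, including 2. In \S\ref{inv.sec} we deduce the Killing form of every $G\in H^1(k,E_8)_0$, find all mod 2 invariants of $H^1(*,E_8)_0$, and show that $u$ does not extend to $H^1(*,E_8)$.

When $r(G)=0$, one would like to have $G\cong E(\pi_G)$ over $k$. We prove:

\begin{thm}\label{exact}
For a $k$-group $G$ of type $E_8$ with $r(G)=0$, the following are equivalent:
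\begin{enumerate}
\item $G\cong E(\pi_G)$.
\item $G$ is split by an extension of degree at most $2$.
\item $G(k)$ has an element of order $2$.
\item $G$ becomes isotropic over a tower of quadratic extensions.
\end{enumerate}
\end{thm}

We do not prove that these conditions always hold. We show in \S\ref{exact.sec} that this is equivalent to a positive answer, for the split $E_8$, to Serre's question on torsors with a zero-cycle of degree 1, so it would imply Conjecture II for $E_8$. We answer that question over fields such as $\Q(s_1,\dots,s_n)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Groups of type $E_8$ from hermitian forms}

\begin{para}\label{setup}
Fix a split maximal torus $T$ of $E_8$ and a Chevalley basis with root vectors $X_\alpha$. The cocharacter group $\Lambda$ of $T$ is the $E_8$ lattice. Let $\omega\in\mathrm{Aut}(E_8)=E_8$ be the Chevalley involution: it inverts $T$ and sends $X_\alpha$ to $-X_{-\alpha}$. It fixes the standard representatives $n_\alpha$ of the reflections in the Weyl group $W$.

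A subsystem of type $A_8$ gives a homomorphism $\iota\colon\SL_9\to E_8$ with kernel $\mu_3$, and $\omega$ induces $g\mapsto {}^tg^{-1}$ on $\SL_9$. The Rost multiplier of $\iota$ is 1, because $\iota$ takes coroots to coroots. On cocharacters, $\iota$ identifies
\[
\Lambda':=\Big\{x\in\Z^9\ \Big|\ \sum x_i=0\Big\}
\]
with a sublattice of index 3 in $\Lambda$.
\end{para}

\begin{para}\label{constr}
Let $K=k[x]/(x^2-d)$ be a quadratic \'etale algebra, with norm form $n_K=\qform{1,-d}$ and group of norms $N\subseteq\kx$. A hermitian form $h=\qform{c_1,\dots,c_n}$ over $K/k$ is determined by its trace form $q_h=n_K\qform{c_1,\dots,c_n}$, by Jacobson's theorem \cite[10.1.1]{Sch}.

Twisting $\iota$ by $K$, by means of $\omega$, gives a homomorphism
\[
\SU(h_1)\to C_K,
\]
where $h_1=\qform{1,\dots,1}$ has rank 9 and $C_K$ has type $E_8$. (For $K/k=\mathbb{C}/\R$, the group $C_K$ is the compact form.) The set $H^1(k,\SU(h_1))$ classifies hermitian forms $h$ of rank 9 with determinant $1\in\kx/N$, see \cite[29.19]{KMRT}. We define $G(K,h)$ to be the twist of $C_K$ by the image of $h$. It is split by $K$, and there is a homomorphism $\SU(h)\to G(K,h)$ with finite kernel.

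If $K=k\times k$, then $G(K,h)$ is split and $q_h$ is hyperbolic. The statements below are trivial in that case, so in proving them we take $K$ to be a field.

The twist of $T$ is the torus $S=\Lambda\otimes R^1_{K/k}\mathbb{G}_m$ in $C_K$, and the diagonal torus of $\SU(h_1)$ is $S'=\Lambda'\otimes R^1_{K/k}\mathbb{G}_m$. As $\kx/N$ is killed by 2 and $[\Lambda:\Lambda']$ is odd, the natural map
\begin{equation}\label{tori}
H^1(k,S')=\Lambda'\otimes\kx/N\longrightarrow\Lambda\otimes\kx/N=H^1(k,S)
\end{equation}
is an isomorphism. An element on the left is a tuple $(c_1,\dots,c_9)$ in $\kx/N$ with product 1, and its image in $H^1(k,\SU(h_1))$ is $\qform{c_1,\dots,c_9}$.
\end{para}

\begin{eg}\label{h0}
\emph{For $h_0:=\qform{1}\perp4\qform{1,-1}$, the group $G(K,h_0)$ is split.} To see this, note that $\SU(h_0)$ contains a split torus of rank 4. Over an algebraic closure, its weights on the 9-dimensional representation $V$ are $0,\pm\varepsilon_1,\dots,\pm\varepsilon_4$. Its fixed space in
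\[
\mathrm{Lie}(E_8)=\mathfrak{sl}(V)\oplus\wedge^3V\oplus\wedge^3V^*
\]
therefore has dimension $8+4+4=16$. So the semisimple anisotropic kernel of $G(K,h_0)$ has dimension at most 16. For a non-split group of type $E_8$, that kernel has type $D_4$, $D_6$, $D_7$, $E_6$, $E_7$ or $E_8$ by \cite{Ti66}, hence dimension at least 28.
\end{eg}

\begin{prop}\label{herm}
Every group of type $E_8$ that is split by $K$ is isomorphic to some $G(K,h)$, and
\[
r(G(K,h))=e_3(q_h-n_K).
\]
\end{prop}

\begin{proof}
Let $G$ be split by $K$, and let $\sigma$ generate $\mathrm{Gal}(K/k)$. We start with a classical argument, cf.~\cite[Ch.~6]{PR}. If $X$ is the variety of Borel subgroups of $G$, then $R_{K/k}(X_K)$ is rational, so its $k$-points are dense. Hence there is a Borel subgroup $B$ of $G_K$ opposite to $\sigma B$. The intersection $B\cap\sigma B$ is a maximal torus defined over $k$ and split by $K$. On its root system, $\sigma$ exchanges positive and negative roots, so $\sigma$ acts as $-1$.

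Choose an isomorphism $G_K\cong (E_8)_K$ that carries this torus to $T$. The resulting cocycle sends $\sigma$ into $T(K)\,\omega$. That is, $G$ is the twist of $C_K$ by a class in $H^1(k,S)$. By \eqref{tori} this class comes from $H^1(k,S')$, which proves the first claim.

The Rost invariant of $\SU(h_1)$ sends $h$ to $e_3(q_h-q_{h_1})$, see \cite[\S31.B]{KMRT}. Since $\iota$ has Rost multiplier 1, the formula for the Rost invariant of a twist \cite[Lemme~7]{Gi} gives
\[
r(G(K,h))=r(C_K)+e_3(q_h-q_{h_1}).
\]
Subtract the same equation for $h_0$. Its left side is zero by Example \ref{h0}, and $q_{h_0}$ is Witt-equivalent to $n_K$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Groups of type $E_8$ from Pfister forms}

We use freely the basic properties of Pfister forms from \cite[Ch.~X]{Lam}. We also need two deeper facts. First, the kernel of $e_n$ is $I^{n+1}k$ by \cite{OVV}; in particular an $n$-Pfister form is determined by its $e_n$-invariant. Second, by the Arason--Pfister Hauptsatz and Hoffmann's theorem \cite{Ho}:
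\begin{equation}\label{gap}
\parbox{4in}{\emph{A nonzero anisotropic form in $I^4k$ of dimension less than $24$ is similar to a $4$-Pfister form.}}
\end{equation}

\begin{defn}\label{Ga}
For $K$ as in \ref{constr} and $a=(a_1,\dots,a_4)$ with $a_i\in\kx$, set
\begin{align*}
h(a)&:=\qform{1}\perp\qform{a_4}\qform{1,a_1}\qform{1,a_2}\qform{1,a_3},\\
\pi(K,a)&:=n_K\qform{1,a_1}\qform{1,a_2}\qform{1,a_3}\qform{1,a_4}.
\end{align*}
We view $h(a)$ as a hermitian form of rank 9 and determinant 1, and abbreviate $G(K,h(a))$ to $G(K,a)$. The trace form of $h(a)$ is an 18-dimensional neighbor of the 5-Pfister form $\pi(K,a)$.
\end{defn}

This section is devoted to the following result.

\begin{prop}\label{pf}
Up to isomorphism, $G(K,a)$ depends only on the isometry class of $\pi=\pi(K,a)$; call it $E(\pi)$.
\begin{enumerate}
\item We have $r(E(\pi))=0$ and $u(E(\pi))=e_5(\pi)$. The group $E(\pi)$ is split if and only if $\pi$ is hyperbolic.
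\item The groups $E(\pi)$ are exactly the groups of type $E_8$ that have Rost invariant zero and are split by an extension of degree at most $2$.
\end{enumerate}
\end{prop}

\begin{lem}\label{kernel}
We have $r(G(K,h))=0$ if and only if $h\cong h(a)$ for some $a$.
\end{lem}

\begin{proof}
By Proposition \ref{herm}, the Rost invariant vanishes if and only if $q_h\perp\qform{-1}n_K$ lies in $I^4k$. This holds for $h=h(a)$. Conversely, suppose it holds for $h$. The form has dimension 20, so by \eqref{gap} it is Witt-equivalent to $\qform{a_4}\rho$ for some $a_4\in\kx$ and some 4-Pfister form $\rho$, possibly hyperbolic. As $K$ splits $\rho$, we may write $\rho=n_K\qform{1,a_1}\qform{1,a_2}\qform{1,a_3}$. Now $q_h$ and $q_{h(a)}$ are Witt-equivalent and have the same dimension, so $h\cong h(a)$.
\end{proof}

The entry $a_4$ plays a special role in $h(a)$. The Weyl group of $E_8$ removes this asymmetry.

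\begin{lem}\label{sym}
Permuting $a_1,\dots,a_4$ does not change $G(K,a)$.
\end{lem}

\begin{proof}
The space $\Lambda/2\Lambda=\Lambda'/2\Lambda'$ consists of the vectors of even weight in $\FF_2^9$. It carries the nondegenerate quadratic form $Q(x)=(x,x)/2 \bmod 2$, whose value on a vector of weight $2m$ is $m \bmod 2$. Label the nine coordinates by $\{*\}\cup\FF_2^3$. Let $v_1,v_2,v_3$ be the coordinate functions on $\FF_2^3$ and let $v_4$ be the constant function 1, all extended by zero at $*$. Then $G(K,a)$ is the twist of $C_K$ by
\[
\sum v_i\otimes a_i\quad\in\Lambda\otimes\kx/N=H^1(k,S).
\]

The $v_i$ are linearly independent, and every vector in their span $U$ has weight 0, 4 or 8. So $Q$ vanishes on $U$. By Witt's extension theorem \cite[8.3]{EKM}, each permutation of the $v_i$ extends to an isometry of $Q$. Every isometry of $Q$ is induced by some $w\in W$, see \cite[Ch.~VI, \S4, Exercise~1]{Bou}. Finally, $w$ is represented by a product of elements $n_\alpha$, and these lie in $C_K(k)$ because $\omega$ fixes them. Conjugation by an element of $C_K(k)$ acts trivially on $H^1(k,C_K)$, so a class in $H^1(k,S)$ and its translate by $w$ give the same group.
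\end{proof}

\begin{lem}\label{chain}
If $\pi(K,a)\cong\pi(K,b)$, then $G(K,a)\cong G(K,b)$. In particular, $G(K,a)$ is split if $\pi(K,a)$ is hyperbolic.
\end{lem}

\begin{proof}
We adapt the proof of the Elman--Lam chain equivalence theorem \cite[\S X.1]{Lam}, keeping $K$ fixed. Consider two moves on $a$:
\begin{itemize}
\item[(i)] multiply $a_m$ by a nonzero value of $n_K\bigotimes_{i\ne m}\qform{1,a_i}$;
\item[(ii)] for $j\neq m$ with $a_j+a_m\ne0$, replace $(a_j,a_m)$ by $(a_j+a_m,a_ja_m)$.
\end{itemize}
Move (i) with $m=4$ preserves $q_{h(a)}$, because Pfister forms are round. Move (ii) with $(j,m)=(1,2)$ preserves $\qform{1,a_1}\qform{1,a_2}$, hence also $q_{h(a)}$. By Lemma \ref{sym}, it follows that all the moves (i) and (ii), and all permutations, preserve $G(K,a)$. They also preserve $\pi(K,a)$.

Fix $j$ and put $\tau=n_K\bigotimes_{i<j}\qform{1,a_i}$. For $j-1\le m\le4$, write $\gamma_m=\bigotimes_{j\le i\le m}\qform{1,a_i}=\qform{1}\perp\gamma_m'$. We claim that each nonzero value $c$ of $\tau\gamma'_m$ can be brought into position $j$ by moves and permutations that alter only $a_j,\dots,a_m$.

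The claim is empty for $m=j-1$. For $m\ge j$, write $c=y+a_mx$, where $y$ is a value of $\tau\gamma'_{m-1}$ and $x$ is a value of $\tau\gamma_{m-1}$, possibly zero. If $x\ne0$, use (i) to replace $a_m$ by $a_mx$. If $y\ne0$, use induction on $m$ to bring $y$ into position $j$. If both are nonzero, finish with (ii). Otherwise $c$ is already in position $j$ or $m$. This proves the claim.

Now suppose that $a_i=b_i$ for $i<j$. By Witt cancellation, $\tau\gamma'_4$ is isometric to the analogous form built from $b$, so it represents $b_j$. By the claim we can arrange that $a_j=b_j$ as well. Taking $j=1,\dots,4$ in turn transforms $a$ into $b$.

For the last assertion take $b=(-1,1,1,1)$, so that $h(b)\cong h_0$, and apply Example \ref{h0}.
\end{proof}

\begin{lem}\label{uvalue}
We have $u(G(K,a))=e_5(\pi(K,a))$.
\end{lem}

\begin{proof}
The involutions $\omega,v_1(-1),\dots,v_4(-1)$ commute, so they define a homomorphism $\mu_2^{\times5}\to E_8$ over $\Q$. By construction, $G(K,a)$ is the image of $(d,a_1,\dots,a_4)\in H^1(k,\mu_2^{\times5})$. Its Rost invariant is zero by Lemma \ref{kernel}, so $u(G(K,a))$ is an invariant of the five square classes $x_0=(d)$ and $x_i=(-a_i)$. By \cite[p.~40]{GMS},
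\[
u(G(K,a))=\sum_{I\subseteq\{0,\dots,4\}}\lambda_I\cdot\prod_{i\in I}x_i
\]
with unique coefficients $\lambda_I\in H^{5-|I|}(\Q,\Zm2)$. By Lemma \ref{chain}, this invariant vanishes whenever one of the $x_i$ does. Hence $\lambda_I=0$ for every proper subset $I$. The remaining coefficient lies in $\Zm2$. It is nonzero by \eqref{odd.split}, because $G(\mathbb{C},(1,1,1,1))$ is the compact real group.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pf}]
Suppose that $\pi(K,a)\cong\pi(K',a')\cong\pi$. By Lemma \ref{chain}, $G(K,a)$ is split by $K'$. Its Rost invariant is zero, so Proposition \ref{herm} and Lemma \ref{kernel} give $G(K,a)\cong G(K',b)$ for some $b$. Lemma \ref{uvalue} shows that $e_5(\pi(K',b))=e_5(\pi)$, whence $\pi(K',b)\cong\pi(K',a')$. Applying Lemma \ref{chain} once more, we get $G(K,a)\cong G(K',a')$.

Thus $E(\pi)$ is well defined. Claim (1) is contained in Lemmas \ref{kernel}, \ref{chain} and \ref{uvalue}. Claim (2) follows from Proposition \ref{herm} and Lemma \ref{kernel}.
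\end{proof}

\begin{eg}\label{tits}
Let $A$ be a reduced Albert algebra. Then $r(t(A))=g_3(A)=0$, see \cite[\S2]{GS}. An extension of degree at most 2 that kills $f_3(A)$ splits both inputs of Tits's construction, so it splits $t(A)$. Therefore $t(A)\cong E(\pi)$ for some $\pi$, and $e_5(\pi)=f_5(A)$ by \eqref{GS.formula}. In particular, $t(A)$ depends only on $f_5(A)$, and not on $f_3(A)$.
\end{eg}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Classification of $H^1(*,E_8)_0$}

The next lemma reduces an arbitrary group in $H^1(k,E_8)_0$ to one of those just considered.

\begin{lem}\label{deg2}
For each $G\in H^1(k,E_8)_0$ there is an extension $L/k$ of odd degree such that $G_L$ is split by an extension of $L$ of degree at most $2$.
\end{lem}

\begin{proof}
The mod 2 $J$-invariant of $G$ is a tuple $(j_1,\dots,j_4)$, whose entries correspond to the degrees $3,5,9,15$. We use two results about it. For $G\in H^1(k,E_8)_0$, it equals $(0,0,0,0)$ or $(0,0,0,1)$ by \cite[\S8]{Sem}; this is the source of the binary motive from which $u$ is built. And by \cite[Prop.~6.6]{PSZ}, the 2-primary part of the greatest common divisor of the degrees of the finite splitting fields of $G$ is at most $2^{j_1+\dots+j_4}$. Together they show that $G$ has a splitting field $F$ whose degree over $k$ is finite and not divisible by 4.

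Let $k'$ be the fixed field of a Sylow pro-2-subgroup of the absolute Galois group of $k$. Then $F\otimes_kk'$ is a product of fields whose degrees over $k'$ are powers of 2 and add up to $[F:k]$. One of them has degree at most 2, so $G$ is split by $k'(\sqrt d)$ for some $d\in k'$. It follows that $G$ is split by $L(\sqrt d)$ for some finite subextension $L$ of $k'/k$ containing $d$, and $[L:k]$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in characteristic $0$]
Take $L$ as in the lemma. The class $r(G_L)$ has odd order and is killed by 2, so it is zero. By Proposition \ref{pf}, $G_L\cong E(\psi)$ for a 5-Pfister form $\psi$ over $L$, and $u(G)_L=e_5(\psi)$.

Rost proved that a class in $H^n(k,\Zm2)$ that becomes a symbol over an extension of odd degree is a symbol over $k$ \cite[Prop.~2]{Ro}. So $u(G)=e_5(\pi_G)$ for a 5-Pfister form $\pi_G$ over $k$. Then $(\pi_G)_L\cong\psi$, and $G_L\cong E(\pi_G)_L$.

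If $G$ and $E(\pi)$ become isomorphic over some extension of odd degree, then $e_5(\pi)=u(G)$, because restriction to that extension is injective on $H^5(k,\Zm2)$. This gives uniqueness. The claim about $t(A)$ is Example \ref{tits}.
\end{proof}

Statement \eqref{odd.iso} follows, since any two extensions of odd degree embed in a third. The proof also gives a formula for $u$ on all of $H^1(k,E_8)_0$: write $G_L\cong G(K,h)$; then $q_h$ is a Pfister neighbor, and $u(G)_L$ is the symbol of the associated Pfister form.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariants and essential dimension of $H^1(*,E_8)_0$}\label{inv.sec}

\begin{cor}
The module of invariants $H^1(*,E_8)_0\to H^\bullet(*,\Zm2)$ is free over $H^\bullet(k,\Zm2)$, with basis $1,u$. The essential $2$-dimension of $H^1(*,E_8)_0$ is $5$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, an invariant is determined by its values on the groups $E(\pi)$. The invariants of 5-Pfister forms have basis $1,e_5$ by \cite[Part~1, \S18]{GMS}, and these are the restrictions of $1,u$.

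The group $E(\pi)$ descends to $k(d,a_1,\dots,a_4)$, so the essential 2-dimension is at most 5. For the opposite inequality we may assume that $k$ is algebraically closed. If $\pi$ is generic, then $u(E(\pi))$ stays nonzero over all extensions of odd degree, whereas $H^5$ vanishes on fields of transcendence degree less than 5 over $k$.
\end{proof}

For groups of the form $t(A)$, the Killing form was related to $u$ in \cite[\S2]{GS}, using \cite{Ga09}. We can now treat all groups. Write $\pi_G=\qform{1}\perp\pi'_G$.

\begin{cor}
For every $G\in H^1(k,E_8)_0$, the Killing form of $G$ is isometric to $8\qform{-1}\otimes\pi'_G$. In particular,
\[
\Kill_{E_8}-\Kill_G=8\,\pi_G\quad\in I^8k.
\]
\end{cor}

\begin{proof}
By Theorem \ref{main} and Springer's theorem on extensions of odd degree, we may assume that $G=G(K,a)$. We decompose the split Lie algebra under the group $\mu_2^{\times5}$ from Lemma \ref{uvalue}. (This gives the Dempwolff decomposition of \cite{Th}.) Twisting multiplies the Killing form on each eigenspace by the corresponding product of the elements $d,a_1,\dots,a_4$.

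On $\mathrm{Lie}(T)$, the Killing form is $8\qform{60}$, the element $\omega$ acts as $-1$, and the $v_i(-1)$ act trivially. For each pair of roots $\pm\alpha$, the vectors $X_\alpha\mp X_{-\alpha}$ have square length $\mp120$. On them, $\omega$ acts as $\pm1$ and $v_i(-1)$ acts as $(-1)^{(\alpha,v_i)}$.

The 120 pairs $\pm\alpha$ correspond to the vectors of $\Lambda/2\Lambda$ with $Q=1$. The subspace $U=U^\perp$ contains no such vector. Each of its other 15 cosets contains 8 of them, because $Q$ is a nonconstant affine function on that coset. As positive rational numbers are similarity factors of $8\qform1$, we find
\[
\Kill_G\cong8\big(\qform{d}\perp\qform{-1,d}\gamma'\big),\quad\text{where}\quad\qform1\perp\gamma'=\bigotimes_{i=1}^4\qform{1,a_i}.
\]
This is $8\qform{-1}\otimes\pi_G'$.
\end{proof}

\begin{cor}
If $-1$ is a square in $k$, then every invariant $v\colon H^1(*,E_8)\to H^\bullet(*,\Zm2)$ that vanishes on the split group vanishes on $H^1(*,E_8)_0$. Consequently, for any $k$, the invariant $u$ does not extend to $H^1(*,E_8)$.
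\end{cor}

\begin{proof}
By Theorem \ref{main}, it is enough to evaluate $v$ on a group $G(K,a)$ over an extension $F$ of $k$. Fix $K$. The rule $\varphi\mapsto v(G(K,\varphi))$ is an invariant of quadratic forms $\varphi$ of dimension 9 and determinant 1 over extensions of $F$. So it is an $H^\bullet(F,\Zm2)$-linear combination of Stiefel--Whitney classes \cite[Part~1, \S19]{GMS}.

Since $-1$ is a square, the total Stiefel--Whitney class of $\qform{c}\qform{1,a_1}\qform{1,a_2}$ is $1+(a_1)\cdot(a_2)$ for every $c$. That of $h(a)$, viewed as a quadratic form, is the square of this class, namely 1. Hence $v(G(K,a))$ is independent of $a$. It is zero by Example \ref{h0}. The last claim follows by adjoining $\sqrt{-1}$ to $k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Removing the extension of odd degree}\label{exact.sec}

We need three known facts. The first is \cite[Prop.~12.1(1)]{Ga09}:
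\begin{equation}\label{iso}
\parbox{4in}{\emph{An isotropic group of type $E_8$ with Rost invariant zero is split.}}
\end{equation}
The second is \eqref{odd.split} for $p=2$. It is due to Chernousov for $p=3$ and $p=5$ \cite{Ch10,Ch94}, and is contained in \cite{Ti92} for $p\ge7$:
\begin{equation}\label{coprime}
\parbox{4in}{\emph{If $r(G)=0$ and $u(G)=0$, then for every prime $p$ the group $G$ has a splitting field of degree prime to $p$.}}
\end{equation}
Over a quadratically closed field, quadratic forms are split, and the Brauer group has no 2-torsion by Merkurjev's theorem. This gives the third:
\begin{equation}\label{classical}
\parbox{4in}{\emph{A group of type $A_1$, or of type $D_n$ with $n\ge5$, is split by a tower of quadratic extensions.}}
\end{equation}

\begin{proof}[Proof of Theorem \ref{exact}]
Conditions (1) and (2) are equivalent by Proposition \ref{pf}. If they hold, then $G$ contains a torus $S$ as in \ref{constr}, whose 2-torsion subgroup is $\mu_2^{\times8}$. This gives (3). The centralizer of an element of order 2 has type $D_8$ or $A_1\times E_7$, so (3) implies (4) by \eqref{classical}.

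Assume (4). By \eqref{iso}, $G$ is split by the top of a tower $k=k_0\subset\dots\subset k_n$ of quadratic extensions. Suppose first that $u(G)=0$. If $G$ is split over $k_i$ with $i\ge1$, then by Proposition \ref{pf} it is isomorphic over $k_{i-1}$ to some $E(\pi)$ with $e_5(\pi)=0$, so it is split over $k_{i-1}$. Descending the tower, we see that $G$ is split.

In general, $u(G)$ is a symbol by Theorem \ref{main}, so it is killed by an extension $K$ of degree at most 2. The previous paragraph, applied to $G_K$, gives (2).
\end{proof}

Statement (2) below is the case of the split $E_8$ in Serre's question \cite[\S2.4]{Se} on torsors with a zero-cycle of degree 1.

\begin{cor}\label{serre}
The following statements are equivalent, each being understood over all fields of characteristic $0$:
\begin{enumerate}
\item Every group $G$ of type $E_8$ with $r(G)=0$ is isomorphic to $E(\pi_G)$.
\item A group of type $E_8$ is split if the degrees of its finite splitting fields have greatest common divisor $1$.
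\end{enumerate}
\end{cor}

\begin{proof}
A group as in (2) has $r=0$ and $u=0$ by restriction and corestriction, so (1) implies (2). Conversely, assume (2) and let $r(G)=0$. Choose an extension $K$ of degree at most 2 that kills $u(G)$. Then $G_K$ is split by \eqref{coprime} and (2), and Theorem \ref{exact} applies.
\end{proof}

Write $Z(k)$ for the set of $G\in H^1(k,E_8)$ with $r(G)=0$ and $u(G)=0$. By \eqref{coprime}, statement (2) over $k$ says that $Z(k)$ consists of the split group alone.

\begin{prop}\label{rigid}
The maps $Z(k)\to Z(k((s)))$ and $Z(k)\to Z(k(s))$ are surjective.
\end{prop}

\begin{proof}
Put $F=k((s))$ and let $G\in Z(F)$. We first show that $G$ extends to a semisimple group scheme over $k[[s]]$. We use Bruhat--Tits theory \cite[\S\S4.6, 5.1]{BT}, in the spirit of \cite{Gi}.

By Steinberg's theorem, $G$ splits over the maximal unramified extension of $F$. The Galois group of that extension fixes a point of the building. It preserves the types of vertices, because the extended Dynkin diagram of $E_8$ has no symmetries, so it fixes a vertex $x$. Let $H$ be the reductive quotient of the special fiber of the parahoric group scheme at $x$. It is a semisimple $k$-group of inner type, whose diagram is the extended diagram with one node deleted. Split tori of $H$ lift to $G$, and likewise after a finite extension of $k$. There are three cases.

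If $H$ has type $E_8$, then the parahoric group scheme is semisimple.

If $H$ has type $E_7A_1$, $D_8$, $D_5A_3$, $A_7A_1$ or $A_5A_2A_1$, then by \eqref{classical} it becomes isotropic over a tower of quadratic extensions. So does $G$, which is therefore split by Theorem \ref{exact}.

Otherwise $H$ has type $E_6A_2$ or $A_8$ and we put $p=3$, or it has type $A_4A_4$ and we put $p=5$. One factor of $H$ is isogenous to $\SL_1(D)$, where $D$ is a central simple $k$-algebra of $p$-power degree. By \eqref{coprime}, $G$ is split by an extension $F'/F$ of degree prime to $p$. Let $e$ be its ramification index and $k'$ its residue field. In an apartment containing $x$, with a special vertex as origin, every root $\alpha$ has $\alpha(x)\in\frac1p\Z$. The roots of $H$ are those with $\alpha(x)\in\Z$. The roots of the reductive quotient at $x$ over $F'$ are those with $\alpha(x)\in\frac1e\Z$. As $p\nmid e$, the two sets agree, so the latter quotient is $H_{k'}$. It is split because $G_{F'}$ is. Since $p\nmid[k':k]$, the algebra $D$ is split. Hence $H$ and $G$ are isotropic, and $G$ is split by \eqref{iso}.

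In each case $G$ extends over $k[[s]]$, so by Hensel's lemma it comes from a $k$-group $G_0$.

Now let $G\in Z(k(s))$. By the above, $G$ extends over the completed local ring at every closed point of the affine line. It therefore extends to the affine line by patching \cite[Lemma~4.1.3]{Ha}. In characteristic 0, every $E_8$-torsor on the affine line is constant \cite{RR}, so $G$ again comes from a $k$-group $G_0$.

In both situations $G_0$ belongs to $Z(k)$, because the cohomology of $k$ injects into that of $k(s)$ and of $k((s))$.
\end{proof}

\begin{eg}
Let $k_0$ be an algebraically closed field, a local field or a number field. Then $Z(k_0)$ is trivial, by Kneser's theorem and the Hasse principle \cite[Ch.~6]{PR}, together with \eqref{odd.split} at the real places. By the proposition, \emph{a group $G$ of type $E_8$ over $k_0(s_1,\dots,s_n)$ is split if and only if $r(G)=0$ and $u(G)=0$.}

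The same holds over $k=k_0((s_1))\cdots((s_n))$, and also over the quadratic extensions of $k$, which are fields of the same kind. So over such a $k$, the argument for Corollary \ref{serre} shows that $\pi\mapsto E(\pi)$ is a bijection from the 5-Pfister forms onto the kernel of the Rost invariant.
\end{eg}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fields of prime characteristic}

Finally, let $k$ have prime characteristic. We prove Theorem \ref{main} for $k$ by lifting to characteristic 0, a method used for the kernel of the Rost invariant in \cite{Gi} and \cite{Ga01}.

\begin{para}\label{lift}
Let $R$ be a complete discrete valuation ring with residue field $k$ and fraction field $F$ of characteristic 0. Each finite extension of $k$ is the residue field of an extension of $F$ of the same degree. By Hensel's lemma, a $k$-group $G$ of type $E_8$ lifts to $R$, uniquely up to isomorphism, and so does a nonsingular quadratic form $\pi$. Write $G^\natural$ and $\pi^\natural$ for the generic fibers of the lifts. We have:
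\begin{itemize}
\item[(a)] $G^\natural$ determines $G$, because $H^1(R,E_8)\to H^1(F,E_8)$ is injective \cite[Th.~1]{Guo}.
\item[(b)] $\pi^\natural$ determines $\pi$, because a nonsingular form over $R$ that is hyperbolic over $F$ is hyperbolic over $R$.
\item[(c)] $r(G^\natural)$ and $r(G)$ have the same order, by \cite[Th.~2]{Gi}.
\end{itemize}

The constructions in \ref{constr} and \ref{Ga} make sense over $R$ and over $k$, for any quadratic \'etale algebra $K$ and any units $a_i$; here $\qform{1,a_i}$ is read as a bilinear form. Every 5-Pfister form $\pi$ over $k$ has the shape $\pi(K,a)$. Lifting $K$ and $a$ to $R$, we find that $G(K,a)^\natural\cong E(\pi^\natural)$. By (a), the group $E(\pi):=G(K,a)$ depends only on $\pi$. By (c), its Rost invariant is zero.
\end{para}

\begin{lem}\label{good}
Let $G\in H^1(k,E_8)_0$, and let $\Pi$ be the $5$-Pfister form over $F$ attached to $G^\natural$. Then $\Pi\cong\pi^\natural$ for a $5$-Pfister form $\pi$ over $k$.
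\end{lem}

\begin{proof}
We may assume that $\Pi$ is anisotropic. We claim that its nonzero values have even valuation. If not, $\Pi$ has a binary subform representing both 1 and an element of odd valuation. This subform is the norm form of a quadratic extension $F_1/F$ with residue field $k$, and $F_1$ splits $\Pi$. By \eqref{odd.split}, $G^\natural$ is split by an extension of $F_1$ of odd degree. Its residue field has odd degree over $k$ and splits $G$, by (a). Lifting that residue field, we get an extension of $F$ of odd degree that splits $G^\natural$. Then $\Pi$ is hyperbolic, a contradiction.

As $\Pi$ is anisotropic and $F$ is complete, $M=\{x\mid\Pi(x)\in R\}$ is an $R$-lattice. By the claim, the induced form $\overline\Pi$ on $M\otimes_Rk$ is anisotropic. Now $G$ is split by a finite separable extension of $k$. The corresponding unramified extension of $F$ splits $G^\natural$ and hence $\Pi$, so $\overline\Pi$ becomes isotropic over a separable extension. An anisotropic form with zero polar form stays anisotropic over separable extensions, so the polar form of $\overline\Pi$ is nonzero. Therefore $\overline\Pi$ contains a nonsingular plane.

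Lifting this plane to $M$, we see that $\Pi$ has a subform similar to the norm form of an unramified quadratic extension $K/F$. Then $K$ splits $\Pi$, so $\Pi\cong\pi(K,a)$ for some $a$. The $a_i$ are values of $\Pi$, so after multiplying by squares we may take them to be units. Reducing $K$ and $a$ gives $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in prime characteristic]
Take $\pi$ from Lemma \ref{good}. The groups $G^\natural$ and $E(\pi)^\natural$ become isomorphic over an extension $F'/F$ of odd degree. By (a), applied to $F'$, the groups $G$ and $E(\pi)$ become isomorphic over the residue field of $F'$, which has odd degree over $k$.

Suppose that $G$ and $E(\psi)$ also become isomorphic over an extension of odd degree. Lifting that extension shows that the same holds for $G^\natural$ and $E(\psi^\natural)$. Uniqueness in characteristic 0 gives $\psi^\natural\cong\pi^\natural$, so $\psi\cong\pi$ by (b).
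\end{proof}

\end{document}
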